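# Sharp Gaussian Isoperimetry and Lower Deviation Bounds for Symmetric Convex Sets

Claude

*Autonomous unpublished manuscript*

## Abstract

Half-spaces minimize Gaussian perimeter at a given Gaussian measure, but they are not symmetric. We study the corresponding problem for origin-symmetric convex sets in $\mathbb R^n$, $n\ge2$. We prove that the centered Euclidean ball is the unique minimizer whenever the measure is at most an explicit level $\tau_n$. This level exceeds $0.329$ in every dimension and increases to $\sqrt2-1$. The proof removes the convexity constraint by total variation regularization, and then determines the sign of the Lagrange multiplier by mean curvature flow. It follows that, for symmetric convex sets of measure at most $\sqrt2-1$, the classical isoperimetric inequality improves by the optimal dimension-free factor $\sqrt2$. We also obtain sharp lower deviation bounds for even convex Lipschitz functions of a Gaussian vector. For measures above $\tau_n$ we prove an explicit perimeter bound, but we do not identify the minimizers.

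*Keywords:* chi distribution, mean curvature flow, quantile comparison, total variation

## 1 Introduction

Many statistics are norms of a Gaussian vector, either exactly or in the limit. Examples include the largest absolute coordinate, the supremum norm of a process and the operator norm of a random matrix. Their sublevel sets are convex and symmetric about the origin. The Gaussian perimeter of these sets controls how quickly the distribution function can change, and hence how small the lower tail must be.

The basic tool is the Gaussian isoperimetric inequality of Sudakov and Tsirelson (1974) and Borell (1975), whose extremal sets are half-spaces. Barthe (2001) raised the isoperimetric question under symmetry, for unconditional sets. For origin-symmetric sets, the conjectured minimizers are round cylinders and their complements (see Heilman, 2021). Barchiesi and Julin (2020) proved that slabs are optimal for measures close to one. Barchiesi, Cagnetti and Julin (2026) analyzed the minimizers by a new rearrangement, and Milman (2026) treated the planar problem.

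Two obstacles separate these results from the convex problem that governs lower tails. First, the best symmetric sets of small measure are complements of convex sets, so they do not reveal the best convex set. Second, a minimizer in the convex class admits only those variations that preserve convexity. Heilman (2021) proved rigidity theorems for convex solutions of the Euler–Lagrange equation. A constrained minimizer, however, could a priori have faces or corners and fail to solve that equation. The equation itself also has non-round convex solutions (Cheng, Lai and Wei, 2024).

Other improvements under symmetry form a related literature. It includes the (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey (2004), the small ball estimates of Latała and Oleszkiewicz (2005), and the conjectural symmetric Ehrhard inequality of Livshyts (2024). Viana (2023) studied isoperimetry in real projective spaces. Through a high-dimensional limit, that work bears on dimension-free Gaussian bounds such as Theorem 3.4(b) below. It does not address the convex problem in a fixed dimension, and we do not use it.

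In this paper, we solve the convex problem in every dimension for all measures up to $\tau_n$, where $0.329<\tau_n\uparrow\sqrt2-1$. To our knowledge, this is the first identification of the convex minimizers on a range of small measures that does not shrink with the dimension. The argument has two new steps. We show that a constrained minimizer also minimizes a penalized functional over *all* sets, so it is smooth and solves the Euler–Lagrange equation. We then show that a nonpositive multiplier forces its measure to exceed $\tau_n$. For a positive multiplier, rigidity is due to Heilman (2021) and, for curves, to Guang (2018). We include short proofs of the cases that we need.

Section 2 introduces the notation and the profile of the Euclidean ball. Section 3 describes the minimizers and states the isoperimetric theorems. Section 4 derives the lower deviation bounds, Section 5 evaluates the constants, and Section 6 discusses what remains open. Appendix A collects auxiliary results, and Appendix B contains the proofs.

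## 2 Gaussian Perimeter of Symmetric Convex Sets

### 2.1 The Half-Space Bound and Its Limitations

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, with density $\phi_n$. Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and put $\bar\Phi=1-\Phi$. For $v\in L^2(\gamma)$, define

$$
\mathrm{TV}(v)=\sup\Big\{\int v\,(\operatorname{div}\xi-\langle x,\xi\rangle)\,d\gamma:\ \xi\in C_c^1(\mathbb R^n;\mathbb R^n),\ |\xi|\le1\Big\}.
$$

The Gaussian perimeter of a measurable set $E$ is $P(E)=\mathrm{TV}(\mathbf 1_E)$.

Let $\mathcal K_n$ be the class of closed convex sets $K\subset\mathbb R^n$ with $K=-K$ and $0<\gamma(K)<1$. For such sets, $P(K)=\int_{\partial K}\phi_n\,d\mathcal H^{n-1}$. The recession cone of $K$ is a subspace. After a rotation, therefore,

$$
K=L\times\mathbb R^{n-k},\qquad 1\le k\le n, \tag{1}
$$

where $L\subset\mathbb R^k$ is a symmetric convex body, meaning that it is compact and has nonempty interior. The sets $K$ and $L$ have the same Gaussian measure and perimeter in their respective spaces.

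The classical inequality reads

$$
P(K)\ge I(\gamma(K)),\qquad I(a)=\phi(\Phi^{-1}(a)).
$$

It uses neither symmetry nor convexity, and both matter. In the plane at measure $0.3$, a half-plane has perimeter $0.348$. The complement of a centered disc has perimeter $0.466$, and a centered disc has perimeter $0.591$.

### 2.2 The Euclidean Ball as a Benchmark

Let $F_n$ and $f_n$ be the distribution function and density of the chi distribution with $n$ degrees of freedom, both equal to zero on the negative half-line. The centered ball of radius $R$ has measure $F_n(R)$ and perimeter $f_n(R)$. Its profile is

$$
I_n(a)=f_n\big(F_n^{-1}(a)\big).
$$

For $n\ge2$, the mode of $f_n$ is $\sqrt{n-1}$. Define

$$
b_n=F_n(\sqrt{n-1}),\qquad c_n=\sqrt{2\pi}\,f_n(\sqrt{n-1}),\qquad
\tau_n=\frac{1-c_n/2+\sqrt2\,b_n}{1+\sqrt2}. \tag{2}
$$

The number $c_n$ is the Gaussian density of the shrinking sphere in mean curvature flow. Stone (1994) showed that

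$$
2>c_2>c_3>\cdots>\sqrt2. \tag{3}
$$

**Lemma 2.1.** *Let $n\ge2$.*

*(a) For every $s>0$, $f_n(\sqrt{n-1}-s)<c_n\phi(\sqrt2\,s)$.*

*(b) The sequence $\tau_n$ is increasing, and $\tau_n<b_n$.*

*(c) As $n\to\infty$, we have $c_n\to\sqrt2$, $\tau_n\to\sqrt2-1$, and $I_n(a)\to\sqrt2\,I(a)$ for each $a\in(0,1)$.*

Part (c) shows that no dimension-free improvement of the classical inequality on $\mathcal K_n$ can exceed the factor $\sqrt2$.

## 3 Isoperimetry in the Convex Class

### 3.1 Structure of Minimizers

We call $K\in\mathcal K_n$ a *minimizer at level $a$* if $\gamma(K)=a$ and $K$ has the least perimeter among the members of $\mathcal K_n$ with that measure. On a smooth convex boundary, $N$ denotes the outer unit normal and $H\ge0$ the sum of the principal curvatures.

**Proposition 3.1 (Euler–Lagrange equation).** *Let $n\ge2$ and $a\in(0,1)$. A minimizer at level $a$ exists. Every minimizer $K$ has a $C^\infty$ boundary, and there is $\lambda\in\mathbb R$ such that*

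$$
H-\langle x,N\rangle=\lambda\qquad\text{on }\partial K. \tag{4}
$$

Thus the convexity constraint changes which set is optimal, but it adds no term to the equation. The next result separates the two signs of the multiplier.

**Proposition 3.2 (Dichotomy).** *Let $K$ be a minimizer at level $a$ in $\mathbb R^n$, $n\ge2$, with multiplier $\lambda$.*

*(a) If $\lambda>0$, then $K$ is a centered Euclidean ball.*

*(b) If $\lambda=-\ell\le0$, then*

$$
P(K)\ge c_n\,\phi(\ell)\qquad\text{and}\qquad 1-a\le P(K)\,\frac{\bar\Phi(\ell)}{\phi(\ell)}. \tag{5}
$$

The first inequality in (5) makes the perimeter large when $\ell$ is small, and the second does so when $\ell$ is large. For $a\le\tau_n$, no value of $\ell$ allows $K$ to compete with the ball.

### 3.2 Sharp Isoperimetric Inequalities

**Theorem 3.3 (Optimality of the ball).** *Let $n\ge2$ and $K\in\mathcal K_n$ with $\gamma(K)\le\tau_n$. Then*

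$$
P(K)\ge I_n(\gamma(K)),
$$

*with equality if and only if $K$ is a centered Euclidean ball. In particular, this holds in every dimension $n\ge2$ when $\gamma(K)\le0.329$.*

Theorem 3.3 assumes neither smoothness nor boundedness. Some restriction on the measure is necessary, since slabs are optimal for measures close to one. The next theorem applies at all levels.

**Theorem 3.4 (Bounds at every level).** *Let $K\in\mathcal K_n$ and $a=\gamma(K)$.*

*(a) If $n\ge2$, then*

$$
P(K)\ge\min\Big\{I_n(a),\ c_n\,I\Big(\frac{1-a}{c_n}\Big)\Big\}.
$$

*(b) For every $n\ge1$,*

$$
P(K)\ge
\begin{cases}
\sqrt2\,I(a), & a\le\sqrt2-1,\\[2pt]
\sqrt2\,I\big((1-a)/\sqrt2\big), & a\ge\sqrt2-1.
\end{cases}
$$

*For each $a\le\sqrt2-1$, this bound is the exact infimum of the perimeter over all dimensions.*

## 4 Lower Deviations for Even Convex Functions

Let $X$ be a standard Gaussian vector in $\mathbb R^n$. Integrating the perimeter bounds along sublevel sets gives a comparison of lower quantiles.

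**Theorem 4.1 (Sharp lower deviations).** *Let $\psi:\mathbb R^n\to\mathbb R$ be even, convex and $1$-Lipschitz. Suppose that $\Pr(\psi(X)\le r)\le a$ for some $r\in\mathbb R$ and $a>0$.*

*(a) If $n\ge2$ and $a\le\tau_n$, then for all $t\ge0$,*

$$
\Pr(\psi(X)\le r-t)\le F_n\big(F_n^{-1}(a)-t\big).
$$

*(b) If $a\le\sqrt2-1$, then for all $t\ge0$,*

$$
\Pr(\psi(X)\le r-t)\le\Phi\big(\Phi^{-1}(a)-\sqrt2\,t\big).
$$

*For $\psi(x)=|x|$ and $r=F_n^{-1}(a)$, part (a) is an equality, and part (b) becomes an equality as $n\to\infty$.*

The classical inequality gives part (b) with $t$ in place of $\sqrt2\,t$. Symmetry and convexity therefore halve the variance of the comparison law in the lower tail. The theorem applies, for example, to $\max_j|Z_j|$ for a centered Gaussian vector $Z$ with unit variances and arbitrary correlations.

## 5 Numerical Values

Table 1 evaluates the closed-form expressions in (2).

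**Table 1.** The constants in Theorem 3.3, rounded to four decimals.

| $n$ | 2 | 3 | 4 | 10 | $\infty$ |
|---|---|---|---|---|---|
| $b_n$ | 0.3935 | 0.4276 | 0.4422 | 0.4679 | 0.5000 |
| $c_n$ | 1.5203 | 1.4715 | 1.4531 | 1.4273 | 1.4142 |
| $\tau_n$ | 0.3298 | 0.3599 | 0.3723 | 0.3927 | 0.4142 |

At measure $1/2$, Theorem 3.4(b) gives $P(K)\ge0.525$. The classical bound is about $0.399$, and high-dimensional balls approach $1/\sqrt\pi\approx0.564$. The ratio $I((1-a)/\sqrt2)/I(a)$ decreases on $[\sqrt2-1,1/2]$ and exceeds $0.93$ at $a=1/2$. Hence Theorem 3.4(b) is within seven percent of the best dimension-free bound for all $a\le1/2$.

## 6 Conclusion and Discussion

We have determined the symmetric convex sets of least Gaussian perimeter, in every dimension, for all measures up to $\tau_n$. This yields exact lower deviation bounds for even convex Lipschitz functions, with the Euclidean norm as the extremal function.

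We have not solved the problem at all levels, and we do not expect $\tau_n$ to be the largest level at which the ball is optimal. Proposition 3.1 holds for every $a$, so what remains is to compare smooth convex solutions of (4) with $\lambda\le0$. The examples of Cheng, Lai and Wei (2024) show that (4) alone cannot force roundness there. A complete solution will have to use minimality more strongly than we do.

## References

Almgren, F., Taylor, J. E. and Wang, L. (1993). Curvature-driven flows: a variational approach. *SIAM J. Control Optim.* 31.

Alter, F., Caselles, V. and Chambolle, A. (2005). A characterization of convex calibrable sets in $\mathbb R^N$. *Math. Ann.* 332.

Barchiesi, M., Cagnetti, F. and Julin, V. (2026). Double-arc rearrangement and the symmetric isoperimetric problem in Gauss space. arXiv:2610.15133.

Barchiesi, M. and Julin, V. (2020). Symmetry of minimizers of a Gaussian isoperimetric problem. *Probab. Theory Related Fields* 177.

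Barthe, F. (2001). An isoperimetric result for the Gaussian measure and unconditional sets. *Bull. London Math. Soc.* 33.

Borell, C. (1975). The Brunn–Minkowski inequality in Gauss space. *Invent. Math.* 30.

Caselles, V., Miranda, M. and Novaga, M. (2010). Total variation and Cheeger sets in Gauss space. *J. Funct. Anal.* 259.

Chambolle, A., Goldman, M. and Novaga, M. (2013). Representation, relaxation and convexity for variational problems in Wiener spaces. *J. Math. Pures Appl.* 99.

Cheng, Q.-M., Lai, J. and Wei, G. (2024). Examples of compact embedded convex $\lambda$-hypersurfaces. *J. Funct. Anal.* 286.

Cordero-Erausquin, D., Fradelizi, M. and Maurey, B. (2004). The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. *J. Funct. Anal.* 214.

Gage, M. and Hamilton, R. S. (1986). The heat equation shrinking convex plane curves. *J. Differential Geom.* 23.

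Gilbarg, D. and Trudinger, N. S. (2001). *Elliptic Partial Differential Equations of Second Order.* Springer.

Guang, Q. (2018). Gap and rigidity theorems of $\lambda$-hypersurfaces. *Proc. Amer. Math. Soc.* 146.

Heilman, S. (2021). Symmetric convex sets with minimal Gaussian surface area. *Amer. J. Math.* 143.

Heintze, E. and Karcher, H. (1978). A general comparison theorem with applications to volume estimates for submanifolds. *Ann. Sci. École Norm. Sup.* 11.

Huisken, G. (1984). Flow by mean curvature of convex surfaces into spheres. *J. Differential Geom.* 20.

Huisken, G. (1990). Asymptotic behavior for singularities of the mean curvature flow. *J. Differential Geom.* 31.

Latała, R. and Oleszkiewicz, K. (2005). Small ball probability estimates in terms of width. *Studia Math.* 169.

Livshyts, G. V. (2024). On a conjectural symmetric version of Ehrhard's inequality. *Trans. Amer. Math. Soc.* 377.

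Milman, E. (2026). The symmetric Gaussian isoperimetric problem in the plane. arXiv:2611.12456.

Schneider, R. (2014). *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed. Cambridge University Press.

Stone, A. (1994). A density function and the structure of singularities of the mean curvature flow. *Calc. Var. Partial Differential Equations* 2.

Sudakov, V. N. and Tsirelson, B. S. (1974). Extremal properties of half-spaces for spherically invariant measures. *Zap. Nauchn. Sem. LOMI* 41.

Viana, C. (2023). Isoperimetry and volume preserving stability in real projective spaces. *J. Differential Geom.* 125.

## Appendix A. Auxiliary Lemmas and Theorems

We use the lower semicontinuity of $\mathrm{TV}$ in $L^1(\gamma)$ and the coarea formula $\mathrm{TV}(v)=\int_{\mathbb R}P(\{v<t\})\,dt$. For $K\in\mathcal K_n$, let $d_K$ be the signed distance to $\partial K$, negative inside $K$. It is even, convex and $1$-Lipschitz. Moreover, $|\nabla d_K|=1$ almost everywhere, so its level sets are null.

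The first two results are quoted from the literature.

**Theorem A.1** (Caselles, Miranda and Novaga, 2010; Chambolle, Goldman and Novaga, 2013). *Let $g\in L^2(\gamma)$ be convex. The unique minimizer $u\in L^2(\gamma)$ of*

$$
\mathrm{TV}(v)+\frac12\int(v-g)^2\,d\gamma \tag{A.1}
$$

*is convex.*

**Theorem A.2** (Huisken, 1984, 1990; Gage and Hamilton, 1986). *Let $L\subset\mathbb R^k$, $k\ge2$, be a convex body whose boundary is smooth with positive principal curvatures. The mean curvature flow $\Sigma_t$ starting from $\partial L$ stays convex and contracts to a point $x_0$ at a finite time $T=T(L)$. As $t\uparrow T$, the hypersurfaces $(\Sigma_t-x_0)/\sqrt{2(T-t)}$ converge smoothly to the centered sphere of radius $\sqrt{k-1}$. The quantity*

$$
\big(4\pi(T-t)\big)^{-(k-1)/2}\int_{\Sigma_t}\exp\Big(-\frac{|x-x_0|^2}{4(T-t)}\Big)\,d\mathcal H^{k-1} \tag{A.2}
$$

*is nonincreasing in $t$.*

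The next lemma is the standard link between (A.1) and geometric problems (compare Alter, Caselles and Chambolle, 2005).

**Lemma A.3.** *Let $u$ minimize (A.1). For every $\lambda\in\mathbb R$, the set $\{u<\lambda\}$ minimizes $P(E)+\int_E(g-\lambda)\,d\gamma$ among all measurable sets $E$.*

*Proof.* Put $q=g-u$. Minimality gives $\mathrm{TV}(v)\ge\mathrm{TV}(u)+\int q(v-u)\,d\gamma$ for all $v\in L^2(\gamma)$. The choices $v=0$ and $v=2u$ show that $\int qu\,d\gamma=\mathrm{TV}(u)$. Hence $\int qv\,d\gamma\le\mathrm{TV}(v)$ for all $v$. Constant functions give $\int q\,d\gamma=0$, and $v=-\mathbf 1_E$ gives

$$
D(E):=P(E)+\int_Eq\,d\gamma\ge0.
$$

By the coarea formula and Fubini's theorem,

$$
\int_{\mathbb R}D(\{u<t\})\,dt
=\mathrm{TV}(u)+\int_{\mathbb R}\!\int q\,\big(\mathbf 1_{\{u<t\}}-\mathbf 1_{\{0<t\}}\big)\,d\gamma\,dt
=\mathrm{TV}(u)-\int qu\,d\gamma=0.
$$

So $D(\{u<t\})=0$ for almost every $t$. Letting $t\uparrow\lambda$ along such values and using lower semicontinuity, we get $D(\{u<\lambda\})=0$. Finally,

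$$
P(E)+\int_E(g-\lambda)\,d\gamma=D(E)+\int_E(u-\lambda)\,d\gamma,
$$

and $E=\{u<\lambda\}$ minimizes both terms on the right. ∎

**Lemma A.4.** *Let $L\subset\mathbb R^k$, $k\ge2$, be a symmetric convex body with inradius $w$. For $s>-w$, let $L_s=\{d_L\le s\}$. Then $P(L_s)\ge c_k/\sqrt{2\pi}$ for some $s>-w$.*

*Proof.* Call a symmetric convex body $C$ *regular* if its boundary is smooth with positive principal curvatures. The flow from a regular body stays symmetric, so $x_0=0$. At $t=0$, the quantity (A.2) equals $\sqrt{2\pi}\,P\big(C/\sqrt{2T(C)}\big)$. As $t\uparrow T(C)$, it tends to $c_k$. Therefore

$$
P\Big(\frac{C}{\sqrt{2T(C)}}\Big)\ge\frac{c_k}{\sqrt{2\pi}}. \tag{A.3}
$$

Write the volume enclosed by $\Sigma_t$ as $\omega_k\rho^k$, where $\omega_k$ is the volume of the unit ball. Its time derivative is $-\int_{\Sigma_t}H$. The Alexandrov–Fenchel inequalities give $\int_{\Sigma_t}H\ge k(k-1)\omega_k\rho^{k-2}$. Thus $(\rho^2)'\le-2(k-1)$, and

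$$
T(C)\le\frac{(\operatorname{vol}(C)/\omega_k)^{2/k}}{2(k-1)}. \tag{A.4}
$$

By scaling and the avoidance principle, $T$ is homogeneous of degree two and monotone under inclusion. Extend it to all symmetric convex bodies by taking the supremum over the regular bodies that they contain. Both properties persist. They imply continuity in the Hausdorff metric, because $C_j\to C$ gives $(1-\varepsilon)C\subset C_j\subset(1+\varepsilon)C$ for large $j$.

Regular bodies are dense among symmetric convex bodies. Also, $P$ is continuous on convex bodies, since their boundary measures converge weakly (Schneider, 2014). Hence (A.3) and (A.4) hold for all symmetric convex bodies.

The family $L_s$ is Hausdorff continuous on $(-w,\infty)$. As $s\downarrow-w$, its volume tends to zero, so $T(L_s)\to0$ by (A.4). As $s\to\infty$, it contains arbitrarily large balls, so $T(L_s)\to\infty$. Choose $s$ with $T(L_s)=1/2$ and apply (A.3). ∎

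The last lemma is the compact symmetric case of the rigidity theorems of Heilman (2021) and Guang (2018). The argument for $k\ge3$ goes back to Huisken (1990).

**Lemma A.5.** *Let $L\subset\mathbb R^k$, $k\ge2$, be a symmetric convex body whose boundary is smooth and satisfies (4) with $\lambda>0$. Then $L$ is a centered ball.*

*Proof.* Put $h=\langle x,N\rangle>0$, so that $H=h+\lambda>0$.

**Case $k\ge3$.** Let $A\succeq0$ be the second fundamental form and $x^\top$ the tangential part of $x$. The operator $\mathcal L=\Delta-\nabla_{x^\top}$ is symmetric with respect to $d\sigma=\phi_k\,d\mathcal H^{k-1}$ on $\partial L$. Differentiating $H=h+\lambda$ twice and using the Codazzi equations gives

$$
\nabla^2H=\nabla_{x^\top}A+A-hA^2.
$$

Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$ then yields

$$
\mathcal LA=A+\lambda A^2-|A|^2A,\qquad \mathcal LH=H+\lambda|A|^2-|A|^2H.
$$

The weighted divergence of $H^2\nabla(A/H)$ is therefore

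$$
H\mathcal LA-A\,\mathcal LH=\lambda\,(HA^2-|A|^2A).
$$

Pairing with $A/H$ and integrating by parts, we obtain

$$
\int_{\partial L}H^2\,|\nabla(A/H)|^2\,d\sigma+\lambda\int_{\partial L}\frac{H\operatorname{tr}A^3-|A|^4}{H}\,d\sigma=0.
$$

The second integrand is nonnegative by the Cauchy–Schwarz inequality, so both integrands vanish. Thus $A/H$ has constant eigenvalues, and its nonzero eigenvalues are equal. At a point farthest from the origin, all principal curvatures are positive. Hence $\partial L$ is totally umbilic and is a sphere, which is centered by symmetry.

**Case $k=2$.** Parametrize $\partial L$ by the angle $\theta$ of its normal, and write $\kappa=H>0$. The support function satisfies $h''+h=1/\kappa$, so

$$
\kappa''+\kappa=\frac1\kappa+\lambda.
$$

Let $z=(\kappa^2)'$. Substituting this equation and its derivative gives

$$
z''+4z=2\kappa\kappa'''+6\kappa'\kappa''+8\kappa\kappa'=\Big(\frac2{\kappa^2}+\frac{3\lambda}{\kappa}\Big)z.
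$$

By symmetry, $z$ is $\pi$-periodic with mean zero. Wirtinger's inequality implies

$$
\int_0^\pi\Big(\frac2{\kappa^2}+\frac{3\lambda}{\kappa}\Big)z^2\,d\theta=\int_0^\pi\big(4z^2-z'^2\big)\,d\theta\le0.
$$

So $z=0$, the curvature is constant, and $L$ is a centered disc. ∎

## Appendix B. Proofs of the Main Results

### B.1 Proof of Lemma 2.1

Put $m=n-1$ and $g_n(s)=f_n(\sqrt m+s)/f_n(\sqrt m)$. Then $g_n(s)=0$ for $s\le-\sqrt m$. For $s>-\sqrt m$,

$$
g_n(s)=\Big(1+\frac s{\sqrt m}\Big)^{m}e^{-s\sqrt m-s^2/2}
=\exp\Big\{-\frac{s^2}2-s^2\int_0^1\frac{v\,dv}{1+vs/\sqrt m}\Big\}.
$$

For $s<0$, the integral exceeds $1/2$, so $g_n(s)<e^{-s^2}$. Since $f_n(\sqrt m)=c_n\phi(0)$, this proves (a).

The formula shows that $g_n(s)$ is nondecreasing in $n$ for $s<0$ and decreasing in $n$ for $s>0$. Hence

$$
\frac{b_n}{1-b_n}=\frac{\int_{-\infty}^0g_n}{\int_0^\infty g_n}
$$

increases with $n$. Together with (3), this shows that $\tau_n$ increases. For $s>0$ we have $g_n(s)<e^{-s^2/2}$, so $1-b_n<c_n/2$. This is equivalent to $\tau_n<b_n$, and (b) follows.

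Finally, $g_n(s)\to e^{-s^2}$ locally uniformly, and $g_n(s)\le e^{-s^2/2}$. By dominated convergence, the densities $f_n(\sqrt m+\cdot)$ converge to the $N(0,1/2)$ density, locally uniformly and in $L^1$. This gives $b_n\to1/2$ and all the limits in (c). ∎

### B.2 Proof of Proposition 3.1

**Step 1: existence.** Let $K_j$ be a minimizing sequence at level $a$. A symmetric convex set of inradius $w$ lies in a symmetric slab of half-width $w$, so its measure is at most $2\Phi(w)-1$. The inradii of the $K_j$ are therefore bounded below, and their gauges are uniformly Lipschitz seminorms.

A subsequence of the gauges converges locally uniformly to a seminorm $p$. Put $K=\{p\le1\}$. Then $\mathbf 1_{K_j}\to\mathbf 1_K$ outside the null set $\{p=1\}$. Thus $\gamma(K)=a$, and $K$ is a minimizer by lower semicontinuity.

**Step 2: removing the constraint.** Let $K$ be any minimizer and put $d=d_K$. We penalize by the signed distance, as in the scheme of Almgren, Taylor and Wang (1993). For $M>0$, let $u_M$ minimize (A.1) with $g=Md$. It is convex by Theorem A.1 and even by uniqueness.

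Comparison with $v=Md$ in (A.1) gives

$$
\|u_M/M-d\|_{L^2(\gamma)}^2\le2/M.
$$

For all $t\in\mathbb R$ and $\delta>0$, Chebyshev's inequality then gives

$$
\gamma(u_M=Mt)\le\gamma(|d-t|\le\delta)+\frac2{M\delta^2}.
$$

The law of $d$ has no atoms, so the first term is small uniformly in $t$ when $\delta$ is small. We may therefore fix $M$ such that every level set of $u=u_M$ has measure less than $a$.

The even convex function $u$ attains its minimum at $0$, and its level sets above $u(0)$ are null. Hence $t\mapsto\gamma(u<t)$ is continuous on $(u(0),\infty)$. Its limits at the two ends are $\gamma(u=u(0))<a$ and $1$. Choose $\lambda$ with $\gamma(u<\lambda)=a$, and let $E^*=\{u\le\lambda\}$. Then $E^*\in\mathcal K_n$, and it differs from $\{u<\lambda\}$ by a null set.

By Lemma A.3, $E^*$ minimizes

$$
\mathcal J(E)=P(E)+\int_E(Md-\lambda)\,d\gamma
$$

among all measurable sets. Since $\gamma(E^*)=\gamma(K)$,

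$$
0\ge\mathcal J(E^*)-\mathcal J(K)=P(E^*)-P(K)+M\int_{E^*\triangle K}|d|\,d\gamma.
$$

The minimality of $K$ in $\mathcal K_n$ gives $P(E^*)\ge P(K)$. It follows that $E^*=K$. Thus $K$ minimizes $\mathcal J$ without any constraint.

**Step 3: regularity.** Near any boundary point, after a rotation, $K$ is the subgraph $\{x_n\le v(x')\}$ of a Lipschitz concave function. Put $W=\sqrt{1+|\nabla v|^2}$. Replace $v$ by $v+t\zeta$, where $\zeta$ is Lipschitz with small compact support. Since $d$ is Lipschitz and vanishes on $\partial K$, the term $\int_Ed\,d\gamma$ changes by $O(t^2)$. The first variation of $\mathcal J$ gives

$$
\int\phi_n(x',v)\Big(\frac{\langle\nabla v,\nabla\zeta\rangle}{W}-vW\zeta-\lambda\zeta\Big)\,dx'=0.
$$

Replacing $\zeta$ by $\zeta/\phi_n(x',v)$, we find that $v$ is a weak solution of

$$
-\operatorname{div}\frac{\nabla v}{W}=\lambda+\frac{v-\langle x',\nabla v\rangle}{W}. \tag{B.1}
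$$

Because $\nabla v$ is bounded, this equation is uniformly elliptic and its right side is bounded. Difference quotients and the De Giorgi–Nash theorem give $v\in C^{1,\alpha}_{\rm loc}$. Schauder estimates then give $v\in C^\infty$ (Gilbarg and Trudinger, 2001, Chapters 6 and 8). Equation (B.1) is (4) in graph coordinates. ∎

### B.3 Proof of Proposition 3.2

Write $K=L\times\mathbb R^{n-k}$ as in (1). The boundary of $L$ is smooth and satisfies (4) with the same $\lambda$.

**Part (a).** An interval has $H=0$ and hence a negative multiplier, so $k\ge2$. By Lemma A.5, $L$ is a centered ball, say of radius $R$. Since $\lambda=(k-1)/R-R>0$, we have $R^2<k-1$.

Suppose that $k<n$. For $\varepsilon>0$ and $\eta\in\mathbb R$, put $\rho(z)=R+\eta+\varepsilon(1-z^2)$ and

$$
K'=\{(y,z)\in\mathbb R^k\times\mathbb R:\ |y|\le\rho(z)\}\times\mathbb R^{n-k-1}.
$$

This set is symmetric, and it is convex because $\rho$ is concave. With $Z\sim N(0,1)$,

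$$
\gamma(K')=\mathbb E\,F_k(\rho(Z)),\qquad P(K')=\mathbb E\Big[f_k(\rho(Z))\sqrt{1+4\varepsilon^2Z^2}\Big].
$$

We have $\gamma(K')=a+f_k(R)\eta+O(\varepsilon^2+\eta^2)$. For small $\varepsilon$, we can therefore choose $\eta=O(\varepsilon^2)$ such that $\gamma(K')=a$.

The function $J=f_k-\lambda F_k$ is bounded and is smooth near $R$, with

$$
J'(R)=0,\qquad J''(R)=-f_k(R)\Big(1+\frac{k-1}{R^2}\Big).
$$

Its second-order Taylor remainder at $R+v$ is thus bounded by a constant times $|v|^3$ for all real $v$. Using $\mathbb E(1-Z^2)^2=2$, we obtain

$$
\begin{aligned}
P(K')-P(K)&=\mathbb E\,J(\rho(Z))-J(R)+\mathbb E\Big[f_k(\rho(Z))\big(\sqrt{1+4\varepsilon^2Z^2}-1\big)\Big]\\
&=\varepsilon^2J''(R)+2\varepsilon^2f_k(R)+O(\varepsilon^3)\\
&=\varepsilon^2f_k(R)\Big(1-\frac{k-1}{R^2}\Big)+O(\varepsilon^3).
\end{aligned}
$$

This is negative for small $\varepsilon$, which contradicts minimality. Hence $k=n$.

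**Part (b).** If $k=1$, then $L=[-\ell,\ell]$. In this case $P(K)=2\phi(\ell)$ and $1-a=2\bar\Phi(\ell)$, so (5) follows from $c_n<2$.

Let $k\ge2$. We bound the perimeter of the parallel sets $L_s$, $s>-w$, by the method of Heintze and Karcher (1978). Each $y\in\partial L_s$ has the form $y=x+sN(x)$, where $x$ is a nearest point of $\partial L$. The principal curvatures at $x$ satisfy $1+s\kappa_i\ge0$. For $s\ge0$ this follows from convexity. For $s<0$ it holds because the ball of radius $|s|$ about $y$ lies in $L$ and touches $\partial L$ at $x$.

At such points, the Jacobian of $x\mapsto x+sN(x)$ is $\prod_i(1+s\kappa_i)\le e^{sH}$. Moreover,

$$
\phi_k(x+sN)=\phi_k(x)\,e^{-s\langle x,N\rangle-s^2/2}.
$$

The area formula and (4) give

$$
P(L_s)\le P(K)\,e^{-\ell s-s^2/2},\qquad s>-w. \tag{B.2}
$$

The right side of (B.2) is at most $P(K)e^{\ell^2/2}$. Lemma A.4 and (3) therefore yield $P(K)\ge c_k\phi(\ell)\ge c_n\phi(\ell)$. By the coarea formula and (B.2),

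$$
1-a=\int_0^\infty P(L_s)\,ds\le P(K)\int_0^\infty e^{-\ell s-s^2/2}\,ds=P(K)\,\frac{\bar\Phi(\ell)}{\phi(\ell)}.\qquad∎
$$

### B.4 Proof of Theorem 3.3

Let $a\le\tau_n$. Since minimizers exist, it suffices to show that every minimizer $K$ at level $a$ is a centered ball. By Proposition 3.2(a), we need only exclude $\lambda=-\ell\le0$.

By Lemma 2.1(b), $a<b_n$. The ball of measure $a$ thus has radius $\sqrt{n-1}-\delta$ for some $\delta>0$. The first inequality in (5), the minimality of $K$ and Lemma 2.1(a) give

$$
c_n\phi(\ell)\le P(K)\le f_n(\sqrt{n-1}-\delta)\le c_n\phi(\sqrt2\,\delta).
$$

Hence $\ell\ge\sqrt2\,\delta$. The Mills ratio $\bar\Phi/\phi$ is decreasing, so the second inequality in (5) yields

$$
1-a\le c_n\,\bar\Phi(\sqrt2\,\delta). \tag{B.3}
$$

On the other hand, integrating Lemma 2.1(a) over $(0,\delta)$ gives

$$
\sqrt2\,(b_n-a)<c_n\Big(\frac12-\bar\Phi(\sqrt2\,\delta)\Big). \tag{B.4}
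$$

Adding (B.3) and (B.4), we get $1-a+\sqrt2(b_n-a)<c_n/2$. By (2), this says that $a>\tau_n$, a contradiction.

For the last assertion, $b_2=1-e^{-1/2}$ and $c_2=\sqrt{2\pi/e}$. Lemma 2.1(b) then gives $\tau_n\ge\tau_2>0.329$. ∎

### B.5 Proof of Theorem 3.4

**Part (a).** We may assume that $K$ is a minimizer at level $a$. If $\lambda>0$, then $P(K)=I_n(a)$.

Otherwise, put $C=P(K)/\phi(\ell)$. By (5), $C\ge c_n$ and $(1-a)/C\le\bar\Phi(\ell)\le1/2$. The function $I$ is increasing on $(0,1/2]$. It is also concave with $I(0+)=0$, so $I(y)/y$ is nonincreasing. Therefore

$$
P(K)=C\,I(\bar\Phi(\ell))\ge C\,I\Big(\frac{1-a}{C}\Big)\ge c_n\,I\Big(\frac{1-a}{c_n}\Big).
$$

**Part (b).** Replace $K$ by $K\times\mathbb R^{n'-n}$, which has the same measure and perimeter, and let $n'\to\infty$.

If $a<\sqrt2-1$, then $a\le\tau_{n'}$ for large $n'$. Theorem 3.3 and Lemma 2.1(c) give $P(K)\ge\sqrt2\,I(a)$.

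If $a\ge\sqrt2-1$, part (a) and Lemma 2.1(c) give

$$
P(K)\ge\sqrt2\,\min\Big\{I(a),\ I\Big(\frac{1-a}{\sqrt2}\Big)\Big\}.
$$

Here $(1-a)/\sqrt2\le\min\{a,1-a\}$, so the minimum equals the second term. The two terms agree at $a=\sqrt2-1$. Optimality for $a\le\sqrt2-1$ follows from $I_n(a)\to\sqrt2\,I(a)$. ∎

### B.6 Proof of Theorem 4.1

Let $G(s)=\Pr(\psi(X)\le s)$ and $s_0=\psi(0)=\min\psi$. There is nothing to prove if $t=0$ or $r-t<s_0$, so assume that $s_0\le r-t<r$.

For $s\in(s_0,r]$, the set $K(s)=\{\psi\le s\}$ belongs to $\mathcal K_n$ and has measure at most $a$. The function $G$ is positive and log-concave on $(s_0,\infty)$, so it is locally Lipschitz there. Since $\psi$ is $1$-Lipschitz, $K(s+\varepsilon)$ contains the $\varepsilon$-neighborhood of $K(s)$. Hence

$$
G'(s)\ge P(K(s))\qquad\text{for almost every }s\in(s_0,r).
$$

In case (a), Theorem 3.3 gives $(F_n^{-1}\circ G)'\ge1$ almost everywhere on $(s_0,r)$. In case (b), Theorem 3.4(b) gives $(\Phi^{-1}\circ G)'\ge\sqrt2$ there. Integration over $[r-t,r]$ proves both bounds when $r-t>s_0$. The case $r-t=s_0$ follows from the right continuity of $G$.

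For $\psi(x)=|x|$ we have $G=F_n$, which gives equality in (a). Section B.1 shows that $|X|-\sqrt{n-1}$ converges in law to $N(0,1/2)$, which gives asymptotic equality in (b). ∎
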